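\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumerate}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\allowdisplaybreaks[4]

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ff}{\mathfrak{f}}
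\newcommand{\fg}{\mathfrak{g}}
\newcommand{\db}{\bar{\partial}}
\newcommand{\n}[1]{\left\|#1\right\|}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}
\title[Sharp lifespan in the low Mach number limit]
{Sharp lifespan of large solutions to the $2$D compressible Euler equations in the low Mach number limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the isentropic compressible Euler equations on the plane at small Mach number $\ep$, for smooth compactly supported ill-prepared data of any size and any vorticity.
For polytropic gases we prove that the lifespan $T_\ep$ satisfies $\ep T_\ep\to\tau_*^2$, where $\tau_*$ is explicit and depends only on the acoustic part of the data.
The lower bound holds for every pressure law.
For general data, the previous lower bound was of order $\log\log(1/\ep)$.
For well-prepared data on the torus we obtain the optimal bound $T_\ep\geq c/\ep$.
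The main tool is an energy estimate for the sound waves that involves no derivative of the vorticity and no Lipschitz norm of the velocity.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

This paper concerns the Cauchy problem for the $2$D isentropic compressible Euler equations
\begin{equation}\label{eq:E-1}
\begin{dcases}
\partial_t\rho_\ep+\div(\rho_\ep v_\ep)=0, & t>0,\ x\in\Omega,\\
\rho_\ep\left(\partial_t v_\ep+(v_\ep\cdot\nabla)v_\ep\right)+\frac{1}{\ep^2}\nabla P(\rho_\ep)=0, & t>0,\ x\in\Omega,\\
\rho_\ep(0,x)=1+\ep a_0(x),\quad v_\ep(0,x)=v_0(x), & x\in\Omega,
\end{dcases}
\end{equation}
where $\Omega=\R^2$ or $\T^2$.
Here $\rho_\ep=1+\ep a_\ep>0$ is the density, $v_\ep$ is the velocity, and $\ep>0$ is the Mach number.
The pressure $P$ is smooth on $(0,\infty)$, with $P'>0$ and $P'(1)=1$.
We write $T_\ep$ for the maximal existence time of the $H^3$ solution with density bounded away from zero.

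Our starting point is the work of Fujii and Li \cite{FL}.
They add viscosity and capillarity to \eqref{eq:E-1} on $\R^2$ and show that every large ill-prepared datum in a critical Fourier--Besov space gives a global solution once $\ep$ is small; see \cite{Dan-R,Fuj} for the case without capillarity.
These proofs are stability arguments around the global $2$D incompressible flow.
They use that this flow belongs to $L^1(0,\infty;W^{1,\infty})$, which is an effect of the viscosity.
But $2$D incompressible flows are global without viscosity as well, because the vorticity is transported.
It is therefore natural to ask how long a slightly compressible flow stays smooth when there is no dissipation.
Our aim is to determine this time, including the leading constant.

We first put the system in a more convenient form. Set
\[
\rho(t,x):=\rho_\ep(\ep t,x),\qquad u(t,x):=\ep v_\ep(\ep t,x),\qquad h:=\int_1^\rho\frac{P'(s)}{s}\,ds,
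\]
and let $D:=\partial_t+u\cdot\nabla$. Then $U:=(h,u)$ solves
\begin{equation}\label{eq:E-2}
q(h)Dh+\div u=0,\qquad Du+\nabla h=0,
\end{equation}
where $q:=1/P'(\rho)=1-P''(1)h+O(h^2)$.
The data of \eqref{eq:E-2} have size $\ep$, and the lifespan is $T_\ep/\ep$.
So our question is also the classical lifespan problem for small perturbations of a gas at rest.

We now recall earlier results, in the time scale of \eqref{eq:E-1}.
Klainerman and Majda \cite{KM} proved $T_\ep\geq c$ and justified the incompressible limit for well-prepared data. Ukai \cite{Uk} treated ill-prepared data in the whole space.
For irrotational flows on $\R^2$, the theory of quasilinear wave equations gives $T_\ep\geq c/\ep$, with an explicit constant going back to John \cite{Joh} and H\"ormander \cite{Hor}.
Alinhac \cite{Al-99} showed that this constant is sharp for $2$D quasilinear wave equations under a nondegeneracy condition on the data.
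Following the method of Sideris \cite{Si-85}, Rammaha \cite{Ra} proved $T_\ep\leq C/\ep$ under a sign condition.
Much less is known for flows with vorticity.
Alinhac \cite{Al-93} computed the limit of $\ep T_\ep$ for rotationally invariant data, and Sideris \cite{Si-97} obtained improved lower bounds when the rotational part of the data is small.
For general data, the best bound we know of is
\[
T_\ep\geq c\log\log(1/\ep),
\]
due to Dutrifoy and Hmidi \cite{DH}.
The double logarithm reflects the fact that $\n{\nabla v_\ep(t)}_{L^\infty}$ is only known to be bounded by $e^{Ct}$, and that this norm enters the energy estimates through the Gronwall lemma.

To state our results, we define for $\sigma\in\R$ and $\theta\in\mathbb{S}^1$
\begin{equation}\label{def:F0}
F_0(\sigma,\theta):=-\frac{1}{2\sqrt2\,\pi}\,\partial_\sigma\int_{\theta\cdot y>\sigma}\frac{a_0(y)+\theta\cdot v_0(y)}{\sqrt{\theta\cdot y-\sigma}}\,dy .
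\end{equation}
This is the radiation field of the linear wave with data $(a_0,-\div v_0)$. We put
\begin{equation}\label{def:tau}
\Gamma:=1+\frac{P''(1)}{2},\qquad
\frac{1}{\tau_*}:=\sup_{\sigma,\theta}\left(-2\Gamma\,\partial_\sigma F_0(\sigma,\theta)\right)\in[0,\infty).
\end{equation}
The number $\tau_*$ does not depend on $\curl v_0$. It is finite unless $\Gamma=0$ or $a_0=\div v_0=0$.
Below, $\QQ:=\nabla\Delta^{-1}\div$ and $\PP:=I-\QQ$.

\begin{thm}\label{thm:1}
Let $\Omega=\R^2$ and $a_0,v_0\in C_c^\infty(\R^2)$.
\begin{enumerate}[\rm(1)]
\item For every pressure law,
\[
\liminf_{\ep\downarrow0}\ep T_\ep\geq\tau_*^2 .
\]
Moreover, for each $0<\tau_0<\tau_*$ there is $C>0$ such that, for small $\ep$ and $0\leq t\leq\tau_0^2/\ep$,
\begin{equation}\label{est:thm}
\begin{gathered}
\n{\curl v_\ep(t)}_{L^\infty}\leq C,\qquad
\n{(a_\ep,\QQ v_\ep)(t)}_{L^\infty}\leq C\left(1+t/\ep\right)^{-\frac13},\\
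\n{(\nabla a_\ep,\div v_\ep)(t)}_{L^\infty}\leq C\left(1+t/\ep\right)^{-\frac12}.
\end{gathered}
\end{equation}
\item If $P(\rho)=\rho^\gamma/\gamma$ with $\gamma>1$, then
\[
\lim_{\ep\downarrow0}\ep T_\ep=\tau_*^2 .
\]
\end{enumerate}
\end{thm}

The second theorem is for well-prepared data, and on the torus it uses no dispersion.

\begin{thm}\label{thm:2}
Let $\Omega=\T^2$ or $\R^2$, and let $K>0$.
There exist $c_0,\ep_0>0$, depending only on $K$ and $P$, such that $T_\ep\geq c_0/\ep$ whenever $0<\ep\leq\ep_0$ and $a_0,v_0\in H^\infty(\Omega)$ satisfy
\[
\n{v_0}_{H^3}\leq K,\qquad \n{a_0}_{H^3}+\n{\div v_0}_{H^2}\leq K\ep .
\]
If $\Omega=\R^2$, then $c_0$ may be taken arbitrarily large, with $\ep_0$ depending on $c_0$.
\end{thm}

\begin{rem}
(i) Theorem \ref{thm:1} extends the result of \cite{Al-93} from rotationally invariant data to all data. It needs no smallness of the vorticity, and no sign or nondegeneracy condition.
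By \eqref{est:thm}, the flow is asymptotically incompressible on the whole interval $(0,\tau_0^2/\ep]$.
We do not claim that it stays close to one fixed incompressible solution for that long, since such a solution may be unstable.

(ii) The order $1/\ep$ in Theorem \ref{thm:2} is optimal on $\T^2$ if $\Gamma\neq0$.
Indeed, the plane simple wave with $a_0=\ep\sin x_1$ satisfies the hypotheses and breaks at a time asymptotic to $1/(|\Gamma|\ep)$.

(iii) Our results are for the inviscid system. We do not prove bounds that are uniform in small viscosity or capillarity.
\end{rem}

Let us describe the proof.
We do not compare $u$ with an incompressible flow. We use only that $\curl u/\rho$ is transported, which gives $\n{\nabla u}_{BMO}\leq C\ep$, and we estimate $D^kU$ for $k=1,2,3$.
To reach times of order $\ep^{-2}$ in \eqref{eq:E-2}, the $L^2$ norms of these quantities must grow at a rate $O(\ep^2)$. The direct estimate gives the rate $\n{\nabla u}_{L^\infty}$.
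There are two steps.
First, all terms that are linear in $\nabla u$ turn out to be time derivatives, up to terms with coefficient $u\,\nabla u$.
Second, these last terms have the right size $\ep^2$, but their coefficient is still unbounded. We show in Lemma \ref{lemm:av} that after integration in time they behave as if $\nabla u$ were bounded by $C\ep$.
The reason is that a sound wave crosses the fluid transversally, and that in complex notation $\partial u$ is bounded while $\db u$ is a derivative that can be integrated along the wave.

Several ingredients have precedents.
Material derivatives are used in energy estimates at low Mach number by Lindblad and Luo \cite{LL}, and the regularity of incompressible flows along trajectories goes back to Chemin \cite{Che} and Gamblin \cite{Gam}.
The first cancellation is related to the fact, used by Masmoudi \cite{Mas} and Danchin \cite{Dan-T}, that resonant interaction with an incompressible flow preserves the Sobolev norms of periodic acoustic waves. We implement it as a modified energy, in the spirit of \cite{HITW}.
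The approximate wave of Appendix \ref{sec:a} follows John and H\"ormander.
The upper bound in Appendix \ref{sec:b} combines a convexity argument in the spirit of \cite{Si-85} with the Hopf--Lax formula.

We write $X\lesssim Y$ for $X\leq CY$, and $\jp{t}:=(1+t^2)^{1/2}$. The norm of $L^p(\Omega)$ is $\n{\cdot}_p$, and $O_p(Y)$ denotes a function whose $L^p$ norm is $\lesssim Y$.
An integral without a stated domain is over $\Omega$.
Components of vectors are written as superscripts, repeated component indices are summed, and $w^\perp:=(-w^2,w^1)$.

Section \ref{sec:pre} collects identities and commutator estimates.
Section \ref{sec:lin} contains the linear estimates, and Section \ref{sec:pf} the proof of the theorems.
The two propositions stated at the start of Section \ref{sec:pf} are proved in Appendices \ref{sec:a} and \ref{sec:b}.

\section{Preliminaries}\label{sec:pre}
\subsection{Material derivatives}
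For vector fields $f,g$ we define the vector $(\nabla f)g$ by $((\nabla f)g)^i:=g^j\partial_if^j$, and we write $Mg:=(\nabla u)g$. We also set
\begin{equation}\label{def:J}
\J(f,g):=\div f\div g-\partial_if^j\partial_jg^i=\div\left(g\div f-(g\cdot\nabla)f\right),
\end{equation}
which is symmetric in $f$ and $g$. In terms of $\{\varphi,\psi\}:=\partial_1\varphi\,\partial_2\psi-\partial_2\varphi\,\partial_1\psi$,
\[
\J(f,g)=\{f^1,g^2\}+\{g^1,f^2\},\qquad \curl((\nabla f)g)=\{g^j,f^j\}.
\]
From $[D,\partial_i]=-\partial_iu^j\partial_j$ we obtain
\begin{equation}\label{rules}
\begin{aligned}
(D+M)\nabla\varphi&=\nabla D\varphi,\\
(D+M)((\nabla f)g)&=(\nabla Df)g+(\nabla f)Dg,\\
(D+\div u)\div f&=\div Df+\J(u,f),\\
(D+\div u)\J(f,g)&=\J(Df,g)+\J(f,Dg).
\end{aligned}
\end{equation}
Recall also that $\frac{d}{dt}\int\varphi=\int(D+\div u)\varphi$.

Let $U_k=(h_k,u_k):=D^kU$.
Applying $D+M$ repeatedly to the second equation of \eqref{eq:E-2} gives
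\begin{equation}\label{hier-1}
\begin{aligned}
u_2+\nabla h_1+Mu_1&=0,\\
u_3+\nabla h_2+2Mu_2+(\nabla u_1)u_1&=0,\\
u_4+\nabla h_3+3Mu_3+3(\nabla u_1)u_2+(\nabla u_2)u_1&=0.
\end{aligned}
\end{equation}
Applying $D+\div u=D-qh_1$ repeatedly to the first equation gives
\begin{equation}\label{hier-2}
\begin{aligned}
qh_2+\div u_1+\J(u,u)+\Pi_1&=0,\\
qh_3+\div u_2+3\J(u,u_1)+\Pi_2&=0,\\
qh_4+\div u_3+4\J(u,u_2)+3\J(u_1,u_1)+\Pi_3&=0.
\end{aligned}
\end{equation}
Here $\Pi_k$ is a sum of products $h_{j_1}\cdots h_{j_l}$ with $l\geq2$, $j_i\geq1$ and $j_1+\dots+j_l=k+1$, whose coefficients are smooth functions of $h$.
Since $u_1$ and $(\nabla u_1)u_1$ are gradients, we also have
\begin{equation}\label{hier-3}
\curl u_k+(k-1)\curl(Mu_{k-1})=0,\qquad k=1,2,3 .
\end{equation}
Only first derivatives of $u$ occur in \eqref{hier-1}--\eqref{hier-3}.

\subsection{Useful lemmas}
We recall the classical theory.

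\begin{lemm}\label{lemm:classical}
For small $H^\infty$ data, \eqref{eq:E-2} has a unique local solution, which stays in $H^\infty$ throughout its $H^3$ lifespan.
The quantity $\curl u/\rho$ is transported by $u$, and the energy $\int(\frac12\rho|u|^2+H(\rho))$ is conserved, where $H''=P'/\rho$ and $H(1)=H'(1)=0$.
If the data vanish for $|x|\geq R$, then $U=0$ for $|x|\geq t+R$.
The solution continues beyond a finite time $T$ if $\n{h}_\infty$ stays small and $\nabla h$, $\div u$, $\curl u$ stay bounded on $[0,T)\times\Omega$.
\end{lemm}

See \cite{Maj,Si-85}. The last assertion follows from the $H^3$ energy estimate, whose growth rate is $C\n{\nabla U}_\infty$, and the logarithmic inequality of \cite{BKM}:
\[
\n{\nabla u}_\infty\lesssim1+\n{u}_2+\n{(\div u,\curl u)}_\infty\log(e+\n{u}_{H^3}).
\]

When convenient we identify a vector $w$ with $w^1+iw^2$. Put $\partial:=\frac12(\partial_1-i\partial_2)$ and $\db:=\frac12(\partial_1+i\partial_2)$, so that
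\[
\nabla\varphi=2\db\varphi,\qquad 2\partial w=\div w+i\curl w,\qquad u\cdot\nabla=u\partial+\bar u\db .
\]
Let $\B$ be the Fourier multiplier with symbol $(\xi_1+i\xi_2)/(\xi_1-i\xi_2)$; on $\T^2$ the symbol is $1$ at $\xi=0$.
This is the inverse of the Beurling transform. It is unitary on $L^2$, bounded on $L^p$ for $1<p<\infty$, and satisfies $\partial\B=\db$ and $\overline{\B f}=\B^{-1}\bar f$.

\begin{lemm}\label{lemm:comm}
For a vector field $u$ and a Lipschitz function $c$, we have
\begin{align}
\n{[\B^{\pm1},\partial_iu^j]f}_2&\lesssim\n{\partial u}_\infty\n{f}_2,\label{c-1}\\
\n{[\B^{\pm1},c]f}_3+\n{[c\partial,\B^{\pm1}]f}_2&\lesssim\n{c}_{W^{1,\infty}}\n{f}_2,\label{c-2}\\
\n{[u\cdot\nabla,\B^{\pm1}]f}_2&\lesssim\n{\nabla u}_4\n{f}_4,\label{c-3}
\end{align}
and
\begin{equation}\label{c-4}
\begin{aligned}
[u\cdot\nabla,\B]f&=(\partial\bar u)\B^2f-(\db u)f+O_2(\n{\partial u}_\infty\n{f}_2),\\
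[u\cdot\nabla,\B^{-1}]f&=(\db u)\B^{-2}f-(\partial\bar u)f+O_2(\n{\partial u}_\infty\n{f}_2).
\end{aligned}
\end{equation}
\end{lemm}
\begin{proof}
Since $\db u=\B\partial u$, we have $\n{\nabla u}_{BMO}\lesssim\n{\partial u}_\infty$.
Thus \eqref{c-1} follows from the theorem of Coifman, Rochberg and Weiss \cite{CRW}, which states that $\n{[\B^{\pm1},\varphi]f}_2\lesssim\n{\varphi}_{BMO}\n{f}_2$.
The kernel of $[\B^{\pm1},c]$ is bounded by a multiple of $\min\{|x-y|^{-1},|x-y|^{-2}\}$. This function of $x-y$ is in $L^{6/5}$, which gives the first bound in \eqref{c-2}.
For $X=\alpha_1\partial+\alpha_2\db$ we have
\[
[X,\B]f=\B\left((\partial\alpha_1)f+(\partial\alpha_2)\B f\right)-(\db\alpha_1)f-(\db\alpha_2)\B f,
\]
as one checks by applying $\partial$ to both sides.
On $\T^2$ this holds up to an additive constant of size $O(\n{\nabla(\alpha_1,\alpha_2)}_2\n{f}_2)$.
The remaining assertions follow from this formula, its complex conjugate, and \eqref{c-1}.
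\end{proof}

\section{Linear estimates}\label{sec:lin}
In this section $u$ is a given smooth vector field, and all unknowns are $C^1$ in time with values in $H^\infty$.
The first lemma contains the cancellation at order $\ep$.

\begin{lemm}\label{lemm:cancel}
Assume $\frac12\leq q\leq2$, $|u|\leq1$ and $|\div u|+|Du|+|Dq|+|\nabla q|\lesssim\lambda(t)$.
For a scalar $\eta$ and a vector field $w$, set
\[
\ff:=Dw+\nabla\eta,\qquad \fg:=qD\eta+\div w .
\]
Then, up to errors $O(\lambda\n{(\eta,w)}_2^2)$,
\begin{align}
\frac12\frac{d}{dt}\int(q\eta^2+|w|^2)&=\int(\eta\fg+w\cdot\ff),\label{id-1}\\
\int w\cdot Mw&=\frac{d}{dt}\int q\eta\,u\cdot w-\int\left[(u\cdot w)\fg+q\eta\,u\cdot\ff+(u\cdot w^\perp)\curl w\right].\label{id-2}
\end{align}
\end{lemm}
\begin{proof}
The first identity is the usual energy estimate.
For the second, integrate by parts and use $(w\cdot\nabla)w=\frac12\nabla|w|^2+(\curl w)w^\perp$:
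\[
\int w\cdot Mw=-\int(u\cdot w)\div w+\frac12\int|w|^2\div u-\int(u\cdot w^\perp)\curl w .
\]
Now substitute $\div w=\fg-qD\eta$, and note that
\[
\int q(u\cdot w)D\eta=\frac{d}{dt}\int q\eta\,u\cdot w-\int\eta\,w\cdot(D+\div u)(qu)-\int q\eta\,u\cdot\ff-\frac12\int\eta^2\div(qu).
\]
Both $(D+\div u)(qu)$ and $\div(qu)$ are $O(\lambda)$.
\end{proof}

The next lemma is the key estimate. It assumes no bound on $\n{\nabla u}_\infty$.

\begin{lemm}\label{lemm:av}
Let $I$ be a compact interval with $|I|\leq1$, and let $0<\ep\leq1$ and $\delta>0$. Assume that on $I$
\begin{equation}\label{hyp:av}
\n{u}_{W^{1,8}}+\n{\partial u}_\infty+\n{Du}_{W^{1,4}}\leq C_0\ep,\qquad \tfrac12\leq c\leq2,\qquad|\nabla c|+|Dc|\leq1 .
\end{equation}
Let $z_n$, $n\in\mathbb{Z}$, be complex functions with $z_{n+2}=\B z_n$ and $\n{z_n}_2\leq\delta$. Suppose that, for $n=0,1$,
\begin{equation}\label{chain}
Dz_n+2c\,\partial z_{n+1}=\mathcal{F}_n,\qquad \mathcal{F}_n=\sum_{|l-n|\leq2}\ell_{n,l}(\nabla u)z_l+r_n,
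\end{equation}
where $\n{r_n}_2\leq\delta$ and the $\ell_{n,l}$ are linear forms with constant coefficients bounded by $C_0$.
Then, for $|m|,|n|\leq2$ and every function $G$,
\[
\left|\int_I\!\int G\,\partial_iu^j\,z_mz_n\,dx\,dt\right|\leq C\ep\delta^2\n{G}_{C^{1/2}(I\times\Omega)},
\]
where $C$ depends only on $C_0$.
\end{lemm}
\begin{proof}
We first extend \eqref{chain} to all $n$. Define $\mathcal{F}_n$ by the first equality in \eqref{chain}. Then
\[
\mathcal{F}_{n\pm2}=\B^{\pm1}\mathcal{F}_n+[u\cdot\nabla,\B^{\pm1}]z_n+2[c\partial,\B^{\pm1}]z_{n+1}.
\]
By Lemma \ref{lemm:comm} and induction, $\mathcal{F}_n$ has the form \eqref{chain} for every $n$, with
\begin{equation}\label{growth}
|\ell_{n,l}|\lesssim\jp{n},\qquad\n{r_n}_2\lesssim\jp{n}^2\delta .
\end{equation}
Since $\partial z_{n+1}=\db z_{n-1}$, we also have $Dz_n+2c\,\db z_{n-1}=\mathcal{F}_n$. The two forms of the equation give
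\begin{equation}\label{law}
\begin{aligned}
&2c\left[\db(z_mz_n)+\partial(z_{m+1}z_{n+1})\right]+D(z_{m+1}z_n+z_mz_{n+1})\\
&\qquad=\mathcal{F}_{m+1}z_n+\mathcal{F}_{n+1}z_m+\mathcal{F}_mz_{n+1}+\mathcal{F}_nz_{m+1}.
\end{aligned}
\end{equation}

For $L\geq2$, let $N_L$ be the best constant in the asserted inequality for $|m|,|n|\leq L$.
Since $u$ is smooth, $\sup_LN_L\leq\ep^{-1}\n{\nabla u}_{L^\infty(I\times\Omega)}<\infty$.
We claim that
\begin{equation}\label{rec}
N_L\leq CL^2+\tfrac12N_{L+3}.
\end{equation}
Iterating \eqref{rec} gives $N_2\leq C$, which proves the lemma.

To prove \eqref{rec}, let $\n{G}_{C^{1/2}}=1$.
The entries of $\nabla u$ are linear combinations of $\partial u$, $\db\bar u$, $\db u$ and $\partial\bar u$. The first two are bounded by $C_0\ep$. We consider $\db u$.

Let $\Delta_k$ and $S_k=\sum_{l\leq k}\Delta_l$ be the Littlewood--Paley operators in $x$; see \cite{BCD}. For $k\geq1$,
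\begin{equation}\label{LP}
\begin{gathered}
2^k\n{\Delta_ku}_\infty+\n{\nabla\Delta_ku}_\infty\lesssim\ep,\qquad\n{\nabla S_ku}_\infty\lesssim k\ep,\\
\n{D\Delta_ku}_\infty\lesssim2^{-k/2}\ep .
\end{gathered}
\end{equation}
The first line follows from $\n{\partial u}_\infty+\n{u}_\infty\lesssim\ep$.
For the second, write $D\Delta_ku=\Delta_kDu+[u\cdot\nabla,\Delta_k]u$. The first term is $O(2^{-k/2}\n{\nabla Du}_4)$ by the Bernstein inequality. The second is $O(2^{-3k/4}\n{u}_{C^{3/4}}2^{k/4}\n{\nabla u}_8)$ by its kernel representation.

Extend $G$ outside $I$ by its endpoint values, and let $G_k$ be its mollification in $(t,x)$ at scale $2^{-k}$. Then $|G_k-G|\lesssim2^{-k/2}$ and $|\nabla_{t,x}G_k|\lesssim2^{k/2}$.
For an integer $\kappa\geq1$ set
\[
Y:=\sum_{k>\kappa}G_k\Delta_ku .
\]
By \eqref{LP}, the $k$-th term is $O(2^{-k}\ep)$ and its space-time gradient is $O(\ep)$. Hence
\[
\n{Y}_{C^{1/2}(I\times\Omega)}\lesssim2^{-\kappa/2}\ep .
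\]
It also follows from \eqref{LP} that $|DY|\lesssim\ep$ and that
\[
\nabla Y-G\nabla u=\sum_{k>\kappa}\left[(\nabla G_k)\Delta_ku+(G_k-G)\nabla\Delta_ku\right]-G\nabla S_\kappa u=O(\kappa\ep).
\]
In particular, $\db Y=G\,\db u+O(\kappa\ep)$ and $\partial Y=O(\kappa\ep)$.

Multiply \eqref{law} by $Y/(2c)$ and integrate by parts over $I\times\Omega$.
The left-hand side becomes
\[
-\int_I\!\int G\,(\db u)z_mz_n+O(\kappa\ep\delta^2).
\]
By \eqref{growth} and the definition of $N_{L+3}$, the right-hand side is bounded by
\[
CL^2\ep\delta^2+CL\n{Y/c}_{C^{1/2}}N_{L+3}\,\ep\delta^2 .
\]
For $\partial\bar u$ we argue in the same way, with $\bar u$ in place of $u$ in $Y$ and with $(m-1,n-1)$ in place of $(m,n)$ in \eqref{law}.
Thus $N_L\leq C(\kappa+L^2)+CL2^{-\kappa/2}N_{L+3}$.
Taking $\kappa=L+\kappa_0$ with $\kappa_0$ large gives \eqref{rec}.
\end{proof}

On the plane we shall also use a weak form of dispersion.

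\begin{lemm}\label{lemm:str}
Let $\Omega=\R^2$, $0<\ep\leq1$ and $|I|\leq1/\ep$. If $w=\QQ w$ and
\[
\n{(\eta,w)}_{L^\infty(I;H^1)}+\n{(\partial_t\eta+\div w,\ \partial_tw+\nabla\eta)}_{L^1(I;L^2)}\leq\delta,
\]
then $\n{(\eta,w)}_{L^1(I;L^4)}\lesssim\ep^{-13/14}\delta$.
\end{lemm}
\begin{proof}
We use the Strichartz estimate $\n{e^{\pm it|\nabla|}f}_{L^8(\R;L^4)}\lesssim\n{f}_{\dot H^{3/8}}$; see \cite[Chapter 8]{BCD}.
With the Duhamel formula, it shows that frequencies below $N$ contribute at most $C\ep^{-7/8}N^{3/8}\delta$.
By the Sobolev inequality, frequencies above $N$ contribute at most $C\ep^{-1}N^{-1/2}\delta$. Take $N=\ep^{-1/7}$.
\end{proof}

\section{Proof of Theorems \ref{thm:1} and \ref{thm:2}}\label{sec:pf}
From now on we use the time variable of \eqref{eq:E-2}.
For the data of Theorem \ref{thm:1}, fix $R\geq1$ such that they are supported in $\{|x|\leq R\}$, and put
\[
b(t):=\ep\jp{t}^{-\frac12},\qquad\beta(t,x):=b(t)\jp{t-|x|}^{-1}.
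\]
The first proposition provides the outgoing sound wave.

\begin{prop}\label{prop:wave}
Let $a_0,v_0$ be as in Theorem \ref{thm:1}, and let $0<\tau_0<\tau_*$.
For small $\ep$ there is a smooth $U^\sharp=(h^\sharp,u^\sharp)$ on $[0,\tau_0^2\ep^{-2}]\times\R^2$ such that, with $D^\sharp:=\partial_t+u^\sharp\cdot\nabla$,
\[
\curl u^\sharp=0,\qquad D^\sharp u^\sharp+\nabla h^\sharp=0,\qquad q(h^\sharp)D^\sharp h^\sharp+\div u^\sharp=\cS,
\]
and $U^\sharp(0)=\ep(a_0,\QQ v_0)+O(\ep^2)$ in $H^3$.
For every multi-index $\alpha$,
\begin{gather*}
|\partial_{t,x}^\alpha U^\sharp|\lesssim\beta\quad\text{everywhere},\qquad|\partial_{t,x}^\alpha U^\sharp|\lesssim\ep|x|^{-2}\quad\text{for }|x|\geq t+R,\\
\n{\partial_{t,x}^\alpha\cS(t)}_{L^2\cap L^\infty}\lesssim\ep^2\jp{t}^{-\frac32}.
\end{gather*}
\end{prop}

The second proposition is the upper bound.

\begin{prop}\label{prop:upper}
In the setting of Theorem \ref{thm:1}\,{\rm(2)}, we have $\limsup_{\ep\downarrow0}\ep T_\ep\leq\tau_*^2$.
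\end{prop}

Proposition \ref{prop:wave} is proved in Appendix \ref{sec:a}. Proposition \ref{prop:upper} is proved in Appendix \ref{sec:b}, using the estimates of this section.
It remains to prove Theorem \ref{thm:1}\,(1) and Theorem \ref{thm:2}.

\begin{proof}[Proof of Theorem \ref{thm:1}\,{\rm(1)} and Theorem \ref{thm:2}]
We treat both at once. For Theorem \ref{thm:2} we set $U^\sharp=0$ and $\cS=b=\beta=0$, and $\tau_0>0$ is a parameter. Define
\[
U_k^\sharp:=(D^\sharp)^kU^\sharp,\qquad W_k=(\eta_k,w_k):=U_k-U_k^\sharp,
\]
and
\begin{align*}
\delta(t)&:=\ep^2+\sup_{s\leq t}\sum_{k=1}^3\n{W_k(s)}_2,\\
\lambda(t)&:=\ep^2+b(t)+\n{W_1(t)}_4+\n{W_2(t)}_4 .
\end{align*}
Let $\mathcal{A}(h,u):=-(\div u,\nabla h)$. By the equations, $W_k(0)=\mathcal{A}^kW_0(0)+O(\ep^2)$ in $H^{3-k}$ for $k=1,2,3$.
In both theorems $\mathcal{A}W_0(0)=O(\ep^2)$ in $H^2$. Hence
\begin{equation}\label{initial}
\delta(0)+\n{W_1(0)}_\infty\lesssim\ep^2 .
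\end{equation}

Let $A$ be a large constant to be chosen, and let $\ep\leq1/A$ be small.
We consider an interval $[0,T]$ of existence, with $T\leq\tau_0^2\ep^{-2}$, on which
\begin{equation}\label{boot}
\delta\leq A\ep^2,\qquad\n{W_1}_\infty\leq\ep,\qquad\n{h}_\infty\leq\ep^{\frac12}.
\end{equation}
Implicit constants below do not depend on $A$, $T$ or $\ep$. In the case of Theorem \ref{thm:2} they do not depend on $\tau_0$ either.

\medskip
\noindent\emph{Step 1. Basic bounds.}
By Lemma \ref{lemm:classical}, $\n{U}_2+\n{\curl u}_{L^2\cap L^\infty}\lesssim\ep$.
By \eqref{boot}, $\n{U_1}_{L^2\cap L^\infty}\lesssim\ep$.
Since $\div u=-qh_1$ and $\nabla h=-u_1$, the Calder\'on--Zygmund and Sobolev inequalities give
\begin{equation}\label{basic}
\n{(U,W_0)}_{W^{1,p}}+\n{(U,W_0)}_\infty+\n{\partial u}_\infty\lesssim\ep,\qquad2\leq p<\infty .
\end{equation}
The interaction with $U^\sharp$ is measured by
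\[
E:=\beta\left(|W_0|+|\nabla W_0|\right)+\sum_{|\alpha|\leq3}|\partial_{t,x}^\alpha\cS| .
\]
We claim that
\begin{equation}\label{est:E}
\n{E}_p\lesssim\ep b\quad(2\leq p<\infty),\qquad\n{E}_2\lesssim b\delta+\ep^2\jp{t}^{-\frac32}.
\end{equation}
The first bound follows from \eqref{basic}. So does the second in the region $|x|\leq t/2$, and for $t\leq8R$.

Let $t\geq8R$, and consider the region $|x|\geq t/2$.
We have $\nabla\eta_0=-w_1$ and $\n{\nabla\QQ w_0}_2=\n{\div w_0}_2\lesssim\delta$.
The vorticity $\curl w_0=\curl u$ is $O(\ep)$ in $L^1$ and is supported in $|x|\leq R+C\ep t\leq t/4$. The Biot--Savart law therefore gives $|\nabla\PP w_0|\lesssim\ep|x|^{-2}$ in this region. Hence
\[
\n{\nabla W_0}_{L^2(|x|\geq t/2)}\lesssim\delta+\ep/t .
\]
For $|x|\geq t+R$ we have $W_0=-U^\sharp=O(\ep|x|^{-2})$.
The Hardy inequality along each ray, on the interval $t/2\leq|x|\leq t+R$, now gives
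\begin{equation}\label{hardy}
\n{\jp{t-|x|}^{-1}W_0}_{L^2(|x|\geq t/2)}\lesssim\delta+\ep/t .
\end{equation}
This proves \eqref{est:E}.

\medskip
\noindent\emph{Step 2. Equations for $W_k$ and elliptic estimates.}
The identities \eqref{hier-1}--\eqref{hier-3} hold for $U^\sharp$, up to terms bounded by $C\sum_{|\alpha|\leq3}|\partial_{t,x}^\alpha\cS|$. Put
\[
X_0:=0,\quad X_1:=|W_1|,\quad X_2:=X_1+|W_2|+|\nabla w_1|,\quad X_3:=X_2+|W_3|+|\nabla w_2| .
\]
Subtracting, we obtain for $k=1,2,3$
\begin{equation}\label{diff}
\begin{aligned}
w_{k+1}+\nabla\eta_k+kMw_k&=f_k,\\
q\eta_{k+1}+\div w_k+Q_k&=g_k,\\
\curl w_k+(k-1)\curl(Mw_{k-1})&=O(E),
\end{aligned}
\end{equation}
where $q=q(h)$, $Q_1:=\J(w_0,w_0)$, $Q_k:=(k+1)\J(u,w_{k-1})$ for $k=2,3$, and
\[
|f_k|+|g_k|\lesssim E+(X_1+b)X_k+X_{k-1}^2 .
\]
Moreover,
\begin{equation}\label{DW}
DW_k=W_{k+1}-(w_0\cdot\nabla)U_k^\sharp=W_{k+1}+O(E),\qquad 0\leq k\leq3 .
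\end{equation}

We use the div--curl estimate in \eqref{diff}. For $k=1$ and $p=2,4$, it gives
\[
\n{W_1}_{W^{1,p}}\lesssim\n{W_1}_p+\n{W_2}_p+\ep^2 .
\]
For $k=2$, it then gives
\[
\n{\nabla W_2}_2\lesssim\delta+\n{\nabla u}_4\n{X_2}_4\lesssim\delta+\ep\n{\nabla W_2}_2 .
\]
Therefore
\begin{equation}\label{ell}
\n{(W_1,W_2)}_{H^1}+\n{W_1}_{W^{1,4}}\lesssim\delta,\qquad\n{W_1}_\infty+\n{X_2}_4\lesssim\lambda\lesssim b+\delta\lesssim\ep .
\end{equation}
It follows that $\n{(U_1,\div u,\div w_0)}_\infty\lesssim\lambda$. So Lemma \ref{lemm:cancel} applies, and \eqref{hyp:av} holds with $c:=q^{-1/2}$.
With $\cR:=\lambda\delta+\ep^2\jp{t}^{-3/2}\lesssim\delta$, we get
\begin{equation}\label{est:fg}
\n{(E,f_k,g_k)}_2\lesssim\cR\quad(k\leq3),\qquad\n{(E,f_k,g_k)}_4\lesssim\ep\lambda\quad(k\leq2).
\end{equation}
Since $\n{Mw_{k-1}}_4\lesssim\n{\nabla u}_8\n{w_{k-1}}_{H^1}$, we also have, for $k=2,3$,
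\begin{equation}\label{L4}
\n{w_k+\nabla\eta_{k-1}}_4+\n{DW_{k-1}-W_k}_4\lesssim\ep(\lambda+\delta)\lesssim\delta .
\end{equation}

We call a function $\mathcal{X}(t)$ \emph{negligible}, and write $\mathcal{X}\simeq0$, if for all $t\leq T$
\[
\left|\int_0^t\mathcal{X}\,ds\right|\lesssim\mathcal{Z}(t):=\ep\delta(t)^2+\ep^2\delta(t)+\int_0^t\lambda\delta^2\,ds .
\]
Terms of size $O(\cR\delta)$ are negligible. Since $\ep^2\leq\min\{\lambda,\delta\}$, these include terms of size $O(\ep^2\delta(\lambda+\delta))$.
The time derivative of a quantity of size $O(\ep\delta^2)$ is negligible too.
Our goal in Steps 3--5 is to show that the energies grow by negligible amounts.

\medskip
\noindent\emph{Step 3. Terms with coefficient $u\nabla u$.}
Let $G$ be a component of $u$ multiplied by a smooth function of $h$. Let $\Lambda_1,\Lambda_2$ be components of $\eta_3$, $w_3$ or $\nabla w_2$. We claim that
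\begin{equation}\label{bad}
\int G\,\partial_iu^j\,\Lambda_1\Lambda_2\simeq0 .
\end{equation}
Set $z_0:=\eta_3/c$, $z_1:=w_3$ and $z_{n+2}:=\B z_n$ for $n\in\mathbb{Z}$.
By \eqref{L4}, $w_3=-2\db\eta_2+O_3(\delta)$. Since $\eta_2$ is real, this gives
\[
\bar w_3=z_{-1}+O_3(\delta).
\]
By \eqref{diff} with $k=2$ and the bound $\n{\nabla u}_{12}\n{\nabla w_1}_4\lesssim\ep\delta$, both $2\partial w_2$ and $2\db\bar w_2$ equal $-z_0/c+O_3(\delta)$. Applying $\B^{\pm1}$ and \eqref{c-2} gives
\[
2c\,\db w_2=-z_2+O_3(\delta),\qquad2c\,\partial\bar w_2=-z_{-2}+O_3(\delta).
\]
Thus every component of $\eta_3/c$, $w_3$ and $c\nabla w_2$ is a constant linear combination of $z_{-2},\dots,z_2$, up to $O_3(\delta)$.
The product of such a remainder with $\nabla u$ is $O_2(\ep\delta)$.

By \eqref{diff} with $k=3$ and \eqref{DW}, we have
\begin{align*}
Dz_0+2c\,\partial z_1&=-4c\,\J(u,w_2)-2ic\curl(Mw_2)+O_2(\delta),\\
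Dz_1+2c\,\db z_0&=-3Mw_3+O_2(\delta).
\end{align*}
Since $\db z_0=\partial z_2$, this is a system of the form \eqref{chain}.

In \eqref{bad}, the $O_3(\delta)$ remainders contribute $O(\ep^2\delta^2)$.
For the other terms we use Lemma \ref{lemm:av}. The coefficient is $G$ times a power of $c$, and by \eqref{basic} and $|U_1|\lesssim\ep$ its $C^{1/2}$ norm in $(t,x)$ is $O(\ep)$.
So the integral over $[t-j-1,t-j]\cap[0,t]$ is $O(\ep^2\delta(t-j)^2)$ for each integer $j\geq0$.
As $\delta$ is nondecreasing, the sum over $j$ is $O(\ep^2\delta(t)^2+\ep^2\int_0^t\delta^2)$. This proves \eqref{bad}.

\medskip
\noindent\emph{Step 4. The energies of order $k=2,3$.}
We apply Lemma \ref{lemm:cancel} to $(\eta_k,w_k)$. By \eqref{diff}, \eqref{DW} and \eqref{est:fg},
\[
\ff=-kMw_k+O_2(\cR),\qquad\fg=-(k+1)\J(u,w_{k-1})+O_2(\cR).
\]
Insert these, and the expression for $\curl w_k$, into \eqref{id-2}.
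For $k=3$, the last integral in \eqref{id-2} is a sum of terms of the form \eqref{bad}, up to $O(\cR\delta)$.
For $k=2$, it is bounded by $C\n{u}_\infty\n{\nabla u}_2\n{X_2}_4^2+C\cR\delta\lesssim\cR\delta$. In both cases
\begin{equation}\label{wMw}
\int w_k\cdot Mw_k\simeq0 .
\end{equation}

Next, $\int\eta_{k-1}\J(u,w_{k-1})=O(\ep\delta^2)$, so its time derivative is negligible. By \eqref{rules}, this means
\[
\int D\eta_{k-1}\,\J(u,w_{k-1})+\int\eta_{k-1}\J(u_1,w_{k-1})+\int\eta_{k-1}\J(u,Dw_{k-1})\simeq0 .
\]
By \eqref{L4}, we may replace $D\eta_{k-1}$ by $\eta_k$ in the first integral.
The second integral is $O(\lambda\delta^2)$ by \eqref{ell}.
By \eqref{def:J} and \eqref{L4}, the third equals
\[
\int\nabla\eta_{k-1}\cdot\left((Dw_{k-1}\cdot\nabla)u-Dw_{k-1}\div u\right)\simeq-\int w_k\cdot Mw_k .
\]
Hence $\int\eta_k\J(u,w_{k-1})\simeq0$ by \eqref{wMw}. Now \eqref{id-1} yields
\begin{equation}\label{ene-23}
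\frac{d}{dt}\int(q\eta_k^2+|w_k|^2)\simeq0,\qquad k=2,3 .
\end{equation}

\medskip
\noindent\emph{Step 5. The energy of order one.}
Here we must first remove the pressure gradient of the vortical flow.
In this step we write $w:=w_0$ and $\dot w:=Dw_0$, and we set
\[
\pi:=\QQ\left(w\div w-(w\cdot\nabla)w\right),\qquad\widehat w:=w_1+\pi .
\]
Then $\div\pi=Q_1$, $\QQ\widehat w=\widehat w$, and $\n{\pi}_{W^{1,p}}\lesssim\ep^2$ for $2\leq p<\infty$. Also $\n{\dot w}_{H^1}\lesssim\delta$ by \eqref{DW} and \eqref{ell}.

The field $(D+M)\pi=\partial_t\pi+\nabla(u\cdot\pi)$ is a gradient. By \eqref{rules}, $\div D\pi=2\J(w,\dot w)-\J(u,\pi)$. Hence \eqref{def:J} gives
\begin{gather*}
(D+M)\pi=\QQ\,\Xi,\\
\Xi:=M\pi+(\pi\cdot\nabla)u-\pi\div u+2\dot w\div w-2(\dot w\cdot\nabla)w .
\end{gather*}
In particular, $\n{D\pi}_2\lesssim\ep\delta$.
We apply Lemma \ref{lemm:cancel} to $(\eta_1,\widehat w)$, for which
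\[
\fg=O_2(\cR),\qquad\ff=\QQ\,\Xi-M\widehat w+O_2(\cR)=O_2(\ep\delta+\cR),\qquad\curl\widehat w=0 .
\]
By \eqref{id-2}, $\int\widehat w\cdot M\widehat w\simeq0$.
Since $\dot w=\widehat w-\pi+O(E)$ and $\nabla u=\nabla w+O(b)$, we have
\[
\Xi=\Xi_0-2(\widehat w\cdot\nabla)u+O_2(\lambda\delta),\qquad\Xi_0:=(\nabla w)\pi+3(\pi\cdot\nabla)w .
\]
So \eqref{id-1} gives
\begin{equation}\label{ene-1-0}
\frac12\frac{d}{dt}\int(q\eta_1^2+|\widehat w|^2)\simeq-3\int\widehat w\cdot M\widehat w+\int\widehat w\cdot\Xi_0\simeq\int\widehat w\cdot\Xi_0 .
\end{equation}

The field $\Xi_0$ is almost a divergence. Indeed, since $\curl\pi=0$ and $\div\pi=2\{w^1,w^2\}$,
\begin{align*}
((\nabla w)\pi)^i&=\partial_i(w\cdot\pi)-\partial_j(w^j\pi^i)+\pi^i\div w,\\
(\pi\cdot\nabla)w^i&=\partial_j(\pi^jw^i)-2w^i\{w^1,w^2\}.
\end{align*}
Moreover, $2w^1\{w^1,w^2\}=\{(w^1)^2,w^2\}$ and $2w^2\{w^1,w^2\}=-\{(w^2)^2,w^1\}$, while $\{\varphi,\psi\}=\partial_1(\varphi\partial_2\psi)-\partial_2(\varphi\partial_1\psi)$. Thus
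\[
\Xi_0^i=\partial_j\mathbb{V}^{ij}+O_2(\lambda\delta),
\]
where the entries of $\mathbb{V}$ are linear combinations of products of the types $w\pi$ and $ww\nabla w$. It follows that
\[
\n{\mathbb{V}}_{L^2\cap L^4}\lesssim\ep^3,\qquad\n{D\mathbb{V}}_2\lesssim\ep^2\delta .
\]
Let $\Theta:=\Delta^{-1}\partial_i\partial_j\mathbb{V}^{ij}$, where $\Delta^{-1}\partial_i\partial_j$ is written as a linear combination of $I$, $\B$ and $\B^{-1}$. On $\T^2$ this fixes an irrelevant constant.
By \eqref{c-3}, $\n{\Theta}_2\lesssim\ep^3$ and $\n{D\Theta}_2\lesssim\ep^2\delta$.
As $\widehat w$ is a gradient,
\begin{align*}
\int\widehat w^i\partial_j\mathbb{V}^{ij}&=-\int\Theta\div\widehat w=\int\Theta\,(qD\eta_1-\fg)\\
&=\frac{d}{dt}\int q\Theta\eta_1-\int\eta_1(D+\div u)(q\Theta)-\int\Theta\fg\simeq0 .
\end{align*}
Together with \eqref{ene-1-0}, this gives
\begin{equation}\label{ene-1}
\frac{d}{dt}\int(q\eta_1^2+|\widehat w|^2)\simeq0 .
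\end{equation}

\medskip
\noindent\emph{Step 6. Conclusion.}
From \eqref{initial}, \eqref{ene-23}, \eqref{ene-1} and $\n{\pi}_2\lesssim\ep^2$, we get $\delta(t)^2\lesssim\ep^4+\mathcal{Z}(t)$.
The first two terms of $\mathcal{Z}$ can be absorbed, and the Gronwall lemma gives
\begin{equation}\label{gron}
\delta(T)\leq C_1\ep^2\exp\left(C_1\int_0^T\lambda\,dt\right).
\end{equation}

If $\Omega=\T^2$, then $\lambda\lesssim\delta$, so $\int_0^T\lambda\,dt\lesssim A\tau_0^2$.
We take $A=4C_1$ and then $\tau_0$ small. This gives $\delta(T)\leq A\ep^2/2$.

If $\Omega=\R^2$, we apply Lemma \ref{lemm:str} to $(\eta_1,\widehat w)$ and to $(\eta_2,\QQ w_2)$.
Both pairs are $O(\delta)$ in $H^1$. By the formulas for $\ff$ and $\fg$ above, and since $|u|+|q-1|\lesssim\ep$, both solve the linear acoustic system with a source that is $O_2(\ep\delta+\ep^2\jp{t}^{-3/2})$.
Also $\n{\pi}_4+\n{\PP w_2}_4\lesssim\ep^2$ by \eqref{L4}.
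Summing over $O(1/\ep)$ intervals of length at most $1/\ep$, we obtain
\[
\int_0^T\lambda\,dt\leq C_2+C_2A\ep^{\frac1{14}},
\]
where $C_2$ depends on $\tau_0$ but not on $A$.
We take $A=4C_1e^{C_1C_2}$ and then $\ep$ small. Again $\delta(T)\leq A\ep^2/2$.

In both cases, \eqref{basic} and \eqref{ell} give $\n{h}_\infty\lesssim\ep$ and $\n{W_1}_\infty\lesssim A\ep^2$. So all the inequalities in \eqref{boot} are strictly improved.
By continuity and Lemma \ref{lemm:classical}, the solution exists and satisfies \eqref{boot} on $[0,\tau_0^2\ep^{-2}]$. That is, $T_\ep>\tau_0^2/\ep$.

Finally, in the setting of Theorem \ref{thm:1} we have $\ep^2\lesssim b$ on this interval. Hence $\n{(\nabla h,\div u)}_\infty\lesssim b$.
The Gagliardo--Nirenberg inequality gives
\[
\n{(\eta_0,\QQ w_0)}_\infty\lesssim\n{W_0}_2^{\frac13}\n{(w_1,\div w_0)}_4^{\frac23}\lesssim\ep^{\frac53}\lesssim\ep\jp{t}^{-\frac13}.
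\]
Since $(h,\QQ u)=U^\sharp+(\eta_0,\QQ w_0)$, we obtain \eqref{est:thm} by returning to the variables of \eqref{eq:E-1}.
\end{proof}

\appendix
\section{Proof of Proposition \ref{prop:wave}}\label{sec:a}
We write $x=r\theta$, $\sigma:=r-t$, $\tau:=\ep\sqrt t$ and $\Box:=\partial_t^2-\Delta$.
The notation $f=\cO(\varphi)$ means that $|\partial_{t,x}^\alpha f|\leq C_\alpha\varphi$ for every $\alpha$.
Note that $\ep\lesssim\jp{t}^{-1/2}$ on the time interval under consideration.

\begin{proof}[Proof of Proposition \ref{prop:wave}]
We start with the linear wave. Let $\Box a_L=0$ with data $(a_0,-\div v_0)$.
Then $a_L=\partial_t\mathcal{W}[a_0]-\div\mathcal{W}[v_0]$, where
\[
\mathcal{W}[f]:=\frac1{2\pi}\int(t^2-|x-y|^2)_+^{-\frac12}f(y)\,dy .
\]
In particular, $a_L=\cO(\jp{t}^{-2})$ for $r\leq t/2$, and each derivative gains a factor $\jp{t}^{-1}$.
For $r\geq\max\{2R,t/4\}$, we insert
\[
t^2-|x-y|^2=2r\left(\theta\cdot y-\sigma+\frac{\sigma^2-|y|^2}{2r}\right)
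\]
and obtain Friedlander's representation \cite[Section 6.2]{Hor}:
\begin{equation}\label{Fried}
a_L=r^{-\frac12}F(\sigma,\theta,1/r),\qquad|\partial_\sigma^j\partial_\theta^k\partial_z^lF(\sigma,\theta,z)|\lesssim\jp{\sigma}^{-\frac32-j+l}.
\end{equation}
Here $F=0$ for $\sigma\geq R$, and $F(\cdot,\cdot,0)=F_0$ is given by \eqref{def:F0}.

Define
\[
\Phi_0:=\Delta^{-1}\div v_0,\qquad\Phi:=\Phi_0-\int_0^ta_L\,ds .
\]
Then $\Box\Phi=0$ and $\nabla\Phi_0=\QQ v_0=\cO(\jp{x}^{-2})$, and $\Phi=\Phi_0$ for $r\geq t+R$.
The free wave $\nabla\Phi$ tends to zero pointwise as $t\to\infty$. So $\nabla\Phi=\int_t^\infty\nabla a_L\,ds$, and $\nabla_{t,x}\Phi=\cO(\jp{t}^{-2})$ for $r\leq t/2$.
In the region where \eqref{Fried} holds,
\[
\Phi=\Phi_0-r^{-\frac12}\int_\sigma^\infty F(\sigma',\theta,1/r)\,d\sigma' .
\]
Let $\chi:=\chi_0(4r/t)\chi_0(t/(8R))$, where $\chi_0$ is smooth, vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$.
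Since $\nabla_{t,x}\sigma=(-1,\theta)$, we conclude that for $r\leq t+R$
\begin{equation}\label{lin-as}
\nabla_{t,x}\Phi=\chi t^{-\frac12}F_0(\sigma,\theta)\,(-1,\theta)+\cO(\jp{t}^{-\frac32}).
\end{equation}

We now add the nonlinear correction. Let $V(\tau,\sigma,\theta)$ solve the Burgers equation
\begin{equation}\label{Burgers}
\partial_\tau V+2\Gamma V\partial_\sigma V=0,\qquad V|_{\tau=0}=F_0 .
\end{equation}
By \eqref{def:tau} and the method of characteristics, $V$ is smooth for $\tau\leq\tau_0$. It vanishes for $\sigma\geq R$, and all its derivatives, of order zero included, are $O(\jp{\sigma}^{-3/2})$. Put
\[
\Psi:=\int_\sigma^\infty(F_0-V)\,d\sigma'=-\Gamma\int_0^\tau V^2\,d\tau' .
\]
Then $\Psi$ and all its derivatives are $O(\jp{\sigma}^{-3})$. Also $\Psi$ and its derivatives in $(\sigma,\theta)$ are $O(\tau\jp{\sigma}^{-3})$. We define
\begin{equation}\label{def:phi}
\phi:=\ep\Phi+\ep\chi r^{-\frac12}\Psi(\ep\sqrt t,r-t,\theta),\quad u^\sharp:=\nabla\phi,\quad h^\sharp:=-\partial_t\phi-\tfrac12|\nabla\phi|^2 .
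\end{equation}
The momentum equation holds exactly, and $U^\sharp(0)$ is as stated.
For $r\geq t+R$ we have $\phi=\ep\Phi_0$. There $U^\sharp=\cO(\ep r^{-2})$ and $\cS=\cO(\ep^3r^{-6})$.

Let $r\leq t+R$. Since $\partial_\sigma\Psi=V-F_0$, \eqref{lin-as} gives
\begin{equation}\label{nl-as}
\nabla_{t,x}\phi=\ep\chi t^{-\frac12}V\,(-1,\theta)+\cO(\ep\jp{t}^{-\frac32}).
\end{equation}
Hence $U^\sharp=\cO(\beta)$, and
\[
\cS=-\Box\phi-P''(1)\,\partial_t\phi\,\partial_t^2\phi-2\nabla\phi\cdot\nabla\partial_t\phi+\cO(\beta^3).
\]
Let $\omega:=\ep^2\jp{t}^{-2}\jp{\sigma}^{-1}$, so that $\beta^3\lesssim\omega$.
On the support of $\nabla_{t,x}\chi$ we have $\jp{\sigma}\sim\jp{t}$.
By \eqref{nl-as}, the two quadratic terms therefore add up to
\[
2\Gamma\ep^2\chi t^{-1}V\partial_\sigma V+\cO(\omega).
\]
Next, with $\tau'=\ep/(2\sqrt t)$,
\[
\Box(r^{-\frac12}\Psi)=r^{-\frac12}\left[-2\tau'\partial_\tau V+(\tau')^2\partial_\tau^2\Psi+\tau''\partial_\tau\Psi-r^{-2}\left(\tfrac14+\partial_\theta^2\right)\Psi\right].
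\]
Thus $-\Box\phi=\ep^2\chi t^{-1}\partial_\tau V+\cO(\omega)$.
By \eqref{Burgers} the main terms cancel, and $\cS=\cO(\omega)$.
Since $\n{\omega}_{L^2(r\leq t+R)}\lesssim\ep^2\jp{t}^{-3/2}$, the proof is complete.
\end{proof}

\section{Proof of Proposition \ref{prop:upper}}\label{sec:b}
We keep the notation of Appendix \ref{sec:a}.
If the solution stayed smooth after the time $\tau_*$, then ahead of the first singularity of \eqref{Burgers} it would follow the right branch of the multivalued solution.
We show that this contradicts a lower bound of Hopf--Lax type, which holds for every smooth solution.

\begin{proof}[Proof of Proposition \ref{prop:upper}]
Now $\Gamma=(\gamma+1)/2>0$, and we may assume $\tau_*<\infty$.
Choose $\theta_0$ at which the supremum in \eqref{def:tau} is attained.
By Sard's theorem, there are $\tau_1>\tau_*$, arbitrarily close to $\tau_*$, such that $-1/(2\Gamma\tau_1)$ is a regular value of $\partial_\sigma F_0(\cdot,\theta_0)$.
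Fix such a $\tau_1$. Suppose that, along a sequence $\ep\downarrow0$, the solution of \eqref{eq:E-2} is smooth on $[0,\tau_1^2\ep^{-2}]$. It suffices to derive a contradiction.

\medskip
\noindent\emph{Step 1. The right branch.}
Let $X(\tau,s,\theta):=s+2\Gamma\tau F_0(s,\theta)$ and $X_*(s):=X(\tau_1,s,\theta_0)$.
The function $X_*'$ takes negative values and equals $1$ for $s\geq R$. Its largest zero $s_+$ is simple.
So $X_*>X_*(s_+)$ just to the left of $s_+$, and we can find $y<s_+<y'$ such that
\[
\int_y^{y'}(X_*(s)-\sigma_1)\,ds>0,\qquad\sigma_1:=X_*(y').
\]
Define
\[
\mathcal{H}(s):=\int_s^\infty F_0(\sigma,\theta_0)\,d\sigma-\frac{(\sigma_1-s)^2}{4\Gamma\tau_1}.
\]
Since $\mathcal{H}'=(\sigma_1-X_*)/(2\Gamma\tau_1)$, we have
\begin{equation}\label{HL}
\mathcal{H}(y)>\mathcal{H}(y').
\end{equation}

Let $m:=(y'-s_+)/4$. Choose a smooth function $s_0(\theta)\geq y'-m$, with equality at $\theta_0$, such that $s_0\geq R+2m$ outside a small neighborhood of $\theta_0$.
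If this neighborhood is small enough, then $\partial_sX\geq c_1>0$ for $s\geq s_0(\theta)-2m$ and $0\leq\tau\leq\tau_1$.
For these $s$, the formula $V(\tau,X(\tau,s,\theta),\theta):=F_0(s,\theta)$ defines a smooth solution of \eqref{Burgers}. A change of variables gives
\begin{equation}\label{branch}
\int_{\sigma_1}^\infty V(\tau_1,\sigma,\theta_0)\,d\sigma=\mathcal{H}(y').
\end{equation}
Put $S(\tau,\theta):=X(\tau,s_0(\theta)-m+m\tau/\tau_1,\theta)$.
Then $V$ is defined for $\sigma\geq S-c_1m$, and
\begin{equation}\label{S}
\partial_\tau S\geq2\Gamma V(\tau,S,\theta)+c_1m/\tau_1,\qquad S(\tau_1,\theta_0)<\sigma_1 .
\end{equation}

\medskip
\noindent\emph{Step 2. The solution follows the right branch.}
Let $t_0$ be large and independent of $\ep$. For $t_0\leq t\leq\tau_1^2\ep^{-2}$, set
\[
\Sigma:=r-t-S(\ep\sqrt t,\theta)+t^{-\frac14},\qquad\mathcal{D}_t:=\{\Sigma>0\}.
\]
On $\mathcal{D}_t$, define $U^\flat$ by \eqref{def:phi}, with the present $V$, with $\chi=1$, and with $\Phi-\Phi_0$ in place of $\Phi$.
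Note that $\Box(\Phi-\Phi_0)=0$ for $r>R$. Both $U$ and $U^\flat$ vanish for $\sigma\geq R$.

Let $Z$ stand for $\partial_1$, $\partial_2$ or the generator of rotations $(h,u)\mapsto(\partial_\theta h,\partial_\theta u-u^\perp)$. These commute with the linear acoustic system.
All functions in Appendix \ref{sec:a} are smooth in $\theta$, and $\sigma$ is now bounded. So the computation there gives
\begin{equation}\label{flat}
U^\flat=\ep t^{-\frac12}V\,(1,\theta)+O(\ep t^{-\frac32}),\qquad|Z^\alpha U^\flat|\lesssim\ep t^{-\frac12}.
\end{equation}
It also shows that $Z^\alpha$ of the residual of $U^\flat$ in \eqref{eq:E-2} is $O(\ep^2t^{-3/2})$ in $L^2(\mathcal{D}_t)$.

Put $W:=U-U^\flat$ and $\mathcal{E}(t):=\sum_{|\alpha|\leq6}\n{Z^\alpha W}_{L^2(\mathcal{D}_t)}$.
At the fixed time $t_0$, both $U$ and $U^\flat$ agree with the linear solution up to $O(\ep^2)$ in every Sobolev norm on $\mathcal{D}_{t_0}$. Hence $\mathcal{E}(t_0)\lesssim\ep^2$.
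The Sobolev inequality in the variables $(\sigma,\theta)$ gives $|Z^\alpha W|\lesssim t^{-1/2}\mathcal{E}$ for $|\alpha|\leq4$.

Suppose that $\mathcal{E}\leq\ep^{3/2}$. The sound speed is $c=1+(\Gamma-1)h+O(h^2)$. So by \eqref{S} and \eqref{flat}, on $\{\Sigma=0\}$,
\[
D\Sigma+c|\nabla\Sigma|\leq-\frac{\ep}{2\sqrt t}\left(\frac{c_1m}{\tau_1}-Ct^{-\frac14}-C\ep^{\frac12}\right)-\frac14t^{-\frac54}+Ct^{-\frac32}.
\]
This is negative if $t_0$ is large and $\ep$ is small.
Thus no characteristic enters $\mathcal{D}_t$, and the boundary term in the energy estimate for the symmetric hyperbolic system \eqref{eq:E-2} has the good sign.
The commutators with $Z^\alpha$ come only from the nonlinear terms, and each has a factor that is $O(\ep t^{-1/2})$ in $L^\infty$. We obtain
\[
\mathcal{E}(t)\lesssim\ep^2+\int_{t_0}^t\left(\ep s^{-\frac12}\mathcal{E}(s)+\ep^2s^{-\frac32}\right)ds .
\]
By the Gronwall lemma and continuity,
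\begin{equation}\label{ext}
\mathcal{E}(t)\lesssim\ep^2,\qquad t_0\leq t\leq\tau_1^2\ep^{-2}.
\end{equation}

\medskip
\noindent\emph{Step 3. The lower bound.}
Let $\varrho:=\rho-1$. For our pressure law, $P(\rho)-P(1)-\varrho=(\gamma-1)H(\rho)$. The equations therefore read
\[
\partial_t\varrho+\div(\rho u)=0,\qquad\partial_t(\rho u)+\nabla\varrho+\div\mathbb{M}=0,
\]
where $\mathbb{M}:=\rho u\otimes u+(\gamma-1)HI$.
Energy conservation gives $\int|\mathbb{M}|\lesssim\ep^2$.
Since $H\gtrsim\min\{\varrho^2,|\varrho|\}$, it also gives
\begin{equation}\label{strip}
\int_{\sigma\geq-C}(|\varrho|+\rho|u|)\,dx\lesssim\ep\sqrt t,\qquad t\geq1 .
\end{equation}

Let $\varphi_1(\theta)\geq0$ and $\varphi_2(\sigma)\geq0$ be smooth with integral one, supported near $\theta_0$ and near $0$ respectively.
Let $\varphi_3''=\varphi_2$, with $\varphi_3=0$ near $-\infty$. Put
\[
V_1:=\frac{\sigma_1-y}{2\Gamma\tau_1},\quad\psi(\tau,\sigma,\theta):=\varphi_1(\theta)\varphi_3(\sigma-y-2\Gamma V_1\tau),\quad\mu(t):=\ep t^{-\frac12}V_1 .
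\]
Note that $\mu=O(1/t)$ and $\mu'=O(t^{-2})$.
With $\zeta:=r^{-1/2}\psi(\ep\sqrt t,r-t,\theta)$, define for $1/\ep\leq t\leq\tau_1^2\ep^{-2}$
\[
I(t):=\int\left(\rho u\cdot\nabla\zeta-\varrho\,\partial_t\zeta-2\mu\varrho\,r^{-\frac12}\partial_\sigma\psi\right)dx .
\]
The first two terms of $I$ have derivative $\int(\mathbb{M}:\nabla^2\zeta-\varrho\,\Box\zeta)$. For bounded $\sigma$,
\[
\nabla^2\zeta=r^{-\frac12}\partial_\sigma^2\psi\;\theta\otimes\theta+O(t^{-\frac32}),\qquad\Box\zeta=2\Gamma\mu\,r^{-\frac12}\partial_\sigma^2\psi+O(t^{-\frac52}).
\]
We differentiate the third term of $I$ by the continuity equation. Using \eqref{strip} and $2\Gamma-2=\gamma-1$, we find
\[
I'(t)=\int r^{-\frac12}\partial_\sigma^2\psi\left[\rho(u\cdot\theta-\mu)^2-\mu^2\rho+(\gamma-1)(H-\mu\varrho)\right]dx+O(\ep t^{-2}).
\]
As $H$ is convex and $H''(1)=1$, we have $H-\mu\varrho\geq-\mu^2/2-C|\mu|^3$ for all $\rho>0$.
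So the bracket is at least $-\Gamma\mu^2-\mu^2\varrho-C|\mu|^3$.
Since $\partial_\sigma^2\psi\geq0$ and $\int r^{-1/2}\partial_\sigma^2\psi\,dx=\sqrt t+O(t^{-1/2})$, it follows that
\[
I'(t)\geq-\Gamma V_1^2\ep^2t^{-\frac12}-C\ep t^{-2}.
\]
Integrating in time gives
\begin{equation}\label{I}
I(\tau_1^2\ep^{-2})\geq I(1/\ep)-2\ep\Gamma V_1^2\tau_1-C\ep^2 .
\end{equation}

By \eqref{strip}, at both endpoints
\[
I=\int r^{-\frac12}\partial_\sigma\psi\,(\rho u\cdot\theta+\varrho)\,dx+O(\ep^2).
\]
At $t=1/\ep$ we have $\tau=\sqrt\ep\to0$, and we use \eqref{hardy} and \eqref{nl-as} with $\tau_0=\tau_*/2$.
At $t=\tau_1^2\ep^{-2}$, the support of $\psi$ lies in $\mathcal{D}_t$ by \eqref{S}, provided the supports of $\varphi_1,\varphi_2$ are small. There we use \eqref{flat} and \eqref{ext}.
Dividing \eqref{I} by $2\ep$ and letting $\ep\downarrow0$, we obtain
\[
\iint V(\tau_1)\,\partial_\sigma\psi(\tau_1)\,d\sigma\,d\theta\geq\iint F_0\,\partial_\sigma\psi(0)\,d\sigma\,d\theta-\Gamma V_1^2\tau_1 .
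\]
Finally, let $\varphi_1$ and $\varphi_2$ converge to Dirac masses.
The left-hand side tends to $\mathcal{H}(y')$ by \eqref{branch}, and the right-hand side tends to $\mathcal{H}(y)$. This contradicts \eqref{HL}.
\end{proof}

\end{document}
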